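\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\qedsymbol}{{\it q.e.d}}
\newcommand{\X}{\mathcal X}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathfrak T}
\newcommand{\N}{\mathfrak N}
\newcommand{\LL}{\mathbb L}
\newcommand{\OO}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[The parabolic Atiyah--Jones theorem]{Parabolic bundles on algebraic surfaces:\\ the Atiyah--Jones theorem}
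\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the homological Atiyah--Jones conjecture for stable parabolic bundles. The polarised surface, the simple normal crossing divisor, the rank $r\ge2$, the flag type and the weights are arbitrary. When the second Chern class is large, the moduli space has the integral homology of the space of irreducible orbifold connections modulo gauge, in any given range of degrees. This applies to the singular instantons of Kronheimer and Mrowka. We also compute the stable homotopy groups of the moduli of torsion-free parabolic sheaves.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective surface with an ample divisor $H$, and let $D=D_1+\dots+D_c$ be a simple normal crossing divisor. Moduli spaces of parabolic sheaves on $(X,D)$ go back to Maruyama and Yokogawa \cite{MY}. In gauge theory they appear as the spaces of singular instantons of Kronheimer and Mrowka \cite{KM}. Balaji, Dey and Parthasarathi \cite{BDP} constructed their Donaldson--Uhlenbeck compactification and began the study of large second Chern class. They proved non-emptiness in rank two, under a restriction on the weights, and announced asymptotic irreducibility.

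Non-emptiness and connectedness are statements about $H_0$. In this paper we determine every homology group, once $c_2$ is large compared with the degree.

Fix a topological parabolic bundle $\mathbb E$ of rank $r\ge2$, whose underlying bundle has algebraic first Chern class. Along $D_a$ it carries a flag with $n_a$ steps and multiplicities $r_{a,1},\dots,r_{a,n_a}>0$. We regard it as a bundle on the orbifold $\X$ of order $n_a$ along $D_a$. Let $\mathbb E_k$ be obtained by raising $c_2$ by $k$ inside a ball disjoint from $D$. Let $\mathcal G_k$ be its gauge group, and put $\mathcal B_k=B(\mathcal G_k/U(1))$. This is the homotopy type of the space of irreducible orbifold connections modulo gauge.

For real weights $\alpha$, let $M^\alpha_k$ be the moduli space of $\mu$-stable parabolic bundles of type $\mathbb E_k$. Let $\widetilde M^\alpha_k$ be the moduli space of $\mu$-stable torsion-free parabolic sheaves with the same $K$-class. Either space may be singular.

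\begin{thm}\label{main}
For every $q$ there is a $k_0$ such that the following hold for $k\ge k_0$.
\begin{enumerate}
\item The natural map $M_k^\alpha\to\mathcal B_k$ induces isomorphisms
\[
H_i(M^\alpha_k;\Z)\simeq H_i(\mathcal B_k;\Z),\qquad i\le q .
\]
The same is true when the determinant is fixed on both sides.
\item The stack of $\mu$-stable torsion-free parabolic sheaves is connected, and its $i$-th homotopy group is $K^{-i}(\X)$ for $1\le i\le q$. Up to degree $q$, the Poincar\'e series of $\widetilde M_k^\alpha$ is
\[
(1-t^2)\prod_{j\ge1}\frac{(1+t^{2j-1})^{e_1}}{(1-t^{2j})^{e_0}},
\]
where
\begin{align*}
e_0&=2+b_2(X)+2\sum_a(n_a-1)+\sum_{a<a'}(n_a-1)(n_{a'}-1)\,D_a\cdot D_{a'},\\
e_1&=2b_1(X)+2\sum_a(n_a-1)\,g(D_a).
\end{align*}
\item If $D$ is smooth, $r\ge3$ and all $r_{a,i}\ge2$, then $M_k^\alpha\to\mathcal B_k$ also induces isomorphisms on $\pi_i$ for $i\le q$.
\end{enumerate}
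\end{thm}

Atiyah and Jones \cite{AJ} conjectured a statement of this kind for instantons on $S^4$. It was proved by Boyer, Hurtubise, Mann and Milgram \cite{BHMM}; see also Kirwan \cite{Ki}. Taubes \cite{Ta} identified the direct limit over $k$ on any closed four-manifold. Without parabolic structure, the conjecture was proved for ruled surfaces by Hurtubise and Milgram \cite{HM} and for rational surfaces by Gasparim \cite{Ga}. Li \cite{Li2} computed the first two Betti numbers in rank two on any surface, and Coskun and Woolf \cite{CW} conjectured the stable Betti numbers for sheaves. In the parabolic setting the closest work we know is that of Hurtubise and Murray \cite{HMu}. Their stability theorem for rational curves in flag manifolds of loop groups concerns framed parabolic bundles on $\PP^1\times\PP^1$.

We do not exclude $D=\emptyset$, but our subject is the parabolic case, which has a difficulty of its own. A singularity of an ordinary sheaf can be moved anywhere on the surface. A parabolic sheaf also has singularities of fractional charge, which are trapped on $D$, and no ample curve avoids $D$. We treat them by choosing new weights adapted to these singularities, and by using the Donaldson--Uhlenbeck morphism for the new weights. As in \cite{BDP}, that morphism comes from a Kawamata cover.

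The proof has three parts. In \S3 we prove a Lefschetz theorem, which shows that the homology is independent of large $k$. In \S4 we prove an algebraic substitute for the theorem of Taubes. In \S5 we combine the two, by an induction that also removes the sheaves which are not locally free.

Several ideas are borrowed. Li \cite{Li2} applied Lefschetz theory to the Uhlenbeck compactification. Elementary modifications along curves are the main tool of O'Grady \cite{OG}. Lemma \ref{FL} is in the spirit of Fulton and Lazarsfeld \cite{FL}. Very negative subsheaves are used as in Bifet, Ghione and Letizia \cite{BGL}. The resolution in Lemma \ref{vass} is a form of Vassiliev's method \cite{Va}.

\section{Preliminaries}

\subsection{\it Parabolic sheaves as orbifold sheaves}
Let $\pi:\X\to X$ be the stack obtained by extracting an $n_a$-th root $\D_a$ of each $D_a$. A torsion-free sheaf $E$ on $\X$ is equivalent to the increasing system of torsion-free sheaves
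\[
E_t=\pi_*E\big(\textstyle\sum t_a\D_a\big),\qquad t\in\Z^c,
\]
in which adding $n_a$ to $t_a$ twists by $D_a$ (see \cite{Bis,BV}). This is what we mean by a parabolic sheaf. Bundles on $\X$ correspond to bundles $E_0$ with a flag along each $D_a$. The parabolic degree is $\deg E_0+\sum\alpha_{a,i}r_{a,i}\,D_a\cdot H$, so every parabolic slope differs from $\mu(E_0)$ by a bounded amount.

A class $v$ in the topological $K$-group $K^0(\X)$ is \emph{admissible} if it is algebraic, has rank $r\ge2$, and has all multiplicities $r_{a,i}$ positive. Let $\delta$ be the class of a point of $X\setminus D$, and put $v_k=v-k\delta$. Throughout, $O(1)$ denotes a quantity bounded independently of $k$. Thus $-\chi(v_k,v_k)=2rk+O(1)$.

Let $\T(v)$ be the stack of torsion-free sheaves of class $v$. For $b\ge0$, let $\T^b(v)$ be the open substack where $\mu_{\max}(E_0)\le\mu(E_0)+b$. It is of finite type, because $\pi^*E_0\subset E\subset\pi^*E_0(D)$.

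A \emph{test curve} is a smooth member $C$ of a very ample multiple of $H$ that meets $D$ transversally, away from its nodes. We use the same letter for a curve and for its inverse image in $\X$. Thus $\Coh(C)$ is the stack of coherent sheaves on an orbifold curve. A substack is \emph{bounded} if it is locally closed and of finite type.

For $y\in X$ put $\tau_y(E)=\mathrm{Tor}_1(E,\C_y)$. This is a representation of the stabiliser of $y$, and it vanishes exactly when $E$ is locally free at $y$. For $y\notin D$ we identify it with its dimension.

\subsection{\it The topological models}
Stacks are given their usual homotopy types, by the Borel construction. A family over a compact polyhedron $P$ is a continuous map from $P$ to the analytic stack.

Let $\K(v)$ be the direct limit, over bundles $B$, of the classifying spaces of pairs $(V,a)$. Here $V$ is a topological bundle of class $v+[B]$, and $a:B\to V$ is a continuous homomorphism. This is a component of the $K$-theory space of $\X$.

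A family in $\T(v)$ has resolutions $0\to B\to V\to E\to0$ with $B$ constant: take general extensions by a sufficiently large sum of positive line bundles. This defines a map $\theta:\T(v)\to\K(v)$. It takes exact sequences to sums, as one sees by scaling the extension class.

A \emph{type} $\tau$ consists of a finite set $S\subset X$ and a representation $\tau_y$ for each $y\in S$. Test curves are always chosen disjoint from $S$. Let $A$ be empty or a test curve; if $S=\emptyset$ we also allow $A=X$. Define
\begin{align*}
\T_{\tau,A}&=\{E:\ \tau_y(E)\simeq\tau_y\text{ for }y\in S,\ E\text{ locally free along }A\},\\
\K_{\tau,A}&=\{(V,a):\ \ker a_y\simeq\tau_y\text{ for }y\in S,\ a\text{ injective along }A\}.
\end{align*}
We omit $A$ when it is empty, and we consider only types with $\K_\tau\neq\emptyset$.

The space $\K_\tau$ is the homotopy pull-back of maps $\K\to\prod BU\leftarrow\prod BU(j)\times BU(j')$. So it is connected, and its homotopy groups are finitely generated and abelian. Adding a fixed class supported away from $S$, or twisting by a line bundle on $X$, gives an equivalence between such spaces.

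The space $U/U(s)$ is $2s$-connected, and we have $r\ge2$ and $r_{a,i}\ge1$. Obstruction theory therefore gives two facts. For a test curve $C$, the map $\K_{\tau,C}\to\K_\tau$ is bijective on $\pi_0$ and $\pi_1$. For $v=[\mathbb E]$, we have $\K_{\emptyset,X}(v_k)\simeq B\mathcal G_k$.

\begin{prop}\label{sst}
The class $[\mathbb E]$ is admissible, and $K^i(\X)$ has rank $e_i$. For admissible $v$, the direct limit over $B$ of the stacks of algebraic bundles of class $v+[B]$ is weakly equivalent to $\K(v)$.
\end{prop}

\begin{proof}
By \cite{BLS}, the category of perfect complexes on $\X$ has a semiorthogonal decomposition. Its pieces are one copy of the category of $X$, $n_a-1$ copies of that of $D_a$, and $(n_a-1)(n_{a'}-1)$ copies of that of $D_a\cap D_{a'}$.

Blanc's connective semi-topological $K$-theory and his topological $K$-theory \cite{Bl} are additive for such decompositions. The first agrees on varieties with the theory of Friedlander and Walker \cite{AH}. The second agrees on smooth quotient stacks with equivariant topological $K$-theory \cite{HLP}. This gives the ranks, and the Lefschetz theorem on $(1,1)$-classes then gives admissibility.

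For smooth projective varieties of dimension at most two, the map between the two theories is injective on $\pi_0$ and bijective on higher homotopy groups \cite{FHW}. Hence the same holds for $\X$. Scaling extension classes identifies the semi-topological $K$-theory space with the group completion of the stack of bundles under direct sum (compare \cite{Bl}). Permutations of equal summands act trivially up to homotopy, since $GL_n(\C)$ is connected. So the group completion is the stated direct limit.
\end{proof}

We shall often use the following count for maps $a:B\to V$ of bundles with $[V]-[B]$ admissible.
\begin{enumerate}
\item[$(*)$] At a point of $X\setminus D$, the non-injective values of $a$ have codimension $r+1\ge3$. At a smooth point of $D$ they have codimension at least $2$. If $[V]-[B]$ is the class of a topological bundle, they have codimension at least $1$ at a node of $D$.
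\end{enumerate}
In each case the codimension exceeds the dimension of the stratum of $X$.

\begin{lem}[General position]\label{gp}
Let $V$ be a family of torsion-free sheaves over a polyhedron, and let $B$ be a bundle with $[V]-[B]$ admissible. For $n\gg0$, every family of maps $B(-nH)\to V$ can be perturbed to be injective with torsion-free cokernel. The perturbation can preserve the values at a given finite set of points, and can vanish over a subpolyhedron where the conclusion already holds.

Likewise, on a multiple of a test curve, a family of maps from very negative bundles to sheaves that are generically free of the same rank can be made injective.
\end{lem}

\begin{proof}
The cokernel is torsion-free as soon as the map degenerates at only finitely many points. For $n\gg0$, the values at $m$ further points where $V$ is locally free are independent. By $(*)$ the bad maps then have codimension at least $m$, and $m$ is arbitrary. A section of a vector bundle over a polyhedron can be pushed off a closed algebraic subset of large fibrewise codimension. The second statement is proved in the same way.
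\end{proof}

\subsection{\it Dimension estimates}
A sequence of constructible sets $Z_k$ is \emph{small} if $2rk-\dim Z_k\to\infty$. Dimensions are those of stacks.

\begin{lem}\label{dim}
Fix $v$ and $b$. The following hold in $\T^b(v_k)$.
\begin{enumerate}
\item For a test curve $C$, the locus where $E|_C$ has a locally free quotient of degree $\le-d$ has dimension at most $2rk-rd+O(1)$. For $x\notin D$, the locus $\tau_x=j$ has dimension at most $2rk-j^2+O(1)$.
\item For fixed $t$, the inverse image under $E\mapsto E_t$ of a small set of sheaves on $X$ is small.
\item The locus where $E_0$ has a nonzero subsheaf of smaller rank and of slope $\ge\mu(E_0)-b$ is small.
\item For a fixed line bundle $L$ on $X$, the locus where $\Hom(E,E\otimes L)$ contains a nonzero traceless map is small.
\end{enumerate}
\end{lem}

\begin{proof}
By the Le Potier--Simpson estimate \cite[\S3.3]{HL}, spaces of maps between torsion-free sheaves of bounded rank and bounded Harder--Narasimhan slopes have bounded dimension. By Serre duality, all the obstruction spaces below therefore have dimension $O(1)$.

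(1) The fibres of $E\mapsto E|_C$ have tangent complex $R\Hom(E,E(-C))[1]$, so their dimension is at most $2rk+O(1)$. On $C$, the exact sequences $0\to K\to F\to G\to0$ form a stack of dimension $-\chi(F,F)+\chi(K,G)$. For $G$ locally free this is $r\deg G+O(1)$.

For the second assertion, differentiate the minimal presentation matrix of $E$ at $x$. This gives a map $\Ext^1(E,E)\to\Hom(\C^j,\C^{r+j})$, whose cokernel embeds in $\Ext^2(E,E\otimes^L I_x)$.

(2) Each eigensheaf of $E|_{\D_a}$ is a sheaf of positive rank on a smooth orbifold curve. By the argument of (1), these sheaves lie in a fixed bounded family outside a set of arbitrarily large codimension. Outside that set $E_t|_D$ is bounded. The fibres of $E\mapsto E_t$ then lie in Quot schemes of bounded dimension.

(3) By (2) we may work on $X$. Let $E_1$ be a saturated subsheaf of the stated kind, with quotient $E_2$. The filtered sheaves form a stack of dimension at most $2rk+\chi(E_1,E_2)+O(1)$. Put $\xi=c_1(E_2)/r_2-c_1(E_1)/r_1$, and let $\Delta_1,\Delta_2$ be the normalised discriminants. Then
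\begin{align*}
\chi(E_1,E_2)&=r_1r_2\big(\tfrac12\xi(\xi-K_X)+\chi(\OO_X)-\Delta_1-\Delta_2\big),\\
k+O(1)&=r_1\Delta_1+r_2\Delta_2-\tfrac{r_1r_2}{2r}\,\xi^2 .
\end{align*}
By the Bogomolov inequality and the Hodge index theorem, $\Delta_1$, $\Delta_2$ and $-\xi^2$ are bounded below, and $|\xi K_X|=O(1+|\xi^2|^{1/2})$. Hence $\chi(E_1,E_2)\to-\infty$.

(4) O'Grady \cite[Theorem B]{OG} shows that the semistable sheaves on $X$ with this property have at most $\lambda k+O(\sqrt k)$ moduli, for some $\lambda<2r$. Apply (2) and (3).
\end{proof}

By (3), the stacks $\T^b(v_k)$ for different $b$, and the stable loci for different weights, agree outside small sets. We call any of them a \emph{truncation}.

We call $E$ \emph{unobstructed} if it lies outside the locus in (4), for a sufficiently ample $L$ fixed in advance. At such a point the stack is smooth. Moreover, deformations with fixed determinant restrict smoothly to any given curve together with any set of a bounded number of points.

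\subsection{\it Depth}
In this subsection and in \S3, coefficients lie in an arbitrary prime field $\Lambda$. Local systems may have infinite rank, and sheaves are weakly constructible. No constant will depend on these choices. We write $\LL_!$ for the extension by zero of a local system $\LL$.

A complex has \emph{depth} $\ge n$ if it lies in ${}^pD^{\ge n}$. A local system on a smooth stack of dimension $n$ has depth $n$. A stack is \emph{cut out to dimension $n$} if it is locally defined by $e$ equations in a smooth stack of dimension at least $n+e$. By deformation theory, $\T_\tau(v_k)$ is cut out to dimension $2rk-O(1)$. We use the following standard facts \cite{Sch,HaL}.
\begin{enumerate}
\item[(D1)] Lower bounds on depth are preserved by $Ri_*$ for a locally closed immersion $i$, and by $Rf_!$ for an affine morphism $f$. In particular, on an affine variety $H^i_c$ vanishes below the depth.
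\item[(D2)] Restriction to the zero set of a section of a line bundle lowers depth by at most one.
\item[(D3)] For a complex of depth $\ge n$, cohomology with supports in a closed set of dimension $e$ vanishes in degrees $<n-e$. If a stack is cut out to dimension $n$, the inclusion of the complement of such a set is $(n-e-1)$-connected.
\end{enumerate}

\begin{lem}\label{depth}
Let $\mathfrak Y$ be cut out to dimension $n$ and carry a family of torsion-free sheaves of rank $r$.
\begin{enumerate}
\item Let $\Sigma$ be a union of test curves, and let $Z\subset\Coh(\Sigma)$ be bounded. The locus $E|_\Sigma\in Z$ is cut out to dimension $n-O(1)$. For any local system $\LL$ on it, $\LL_!$ has depth $\ge n-O(1)$. The constants depend only on $Z$. The same holds for bounded substacks of a relative Quot stack over $\Coh(\Sigma)$.
\item Let $\LL$ be a local system on the locus $\tau_x=0$, where $x\notin D$. Then $\LL_!$ has depth $\ge n-rj$ on the open set $\tau_x\le j$.
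\end{enumerate}
\end{lem}

\begin{proof}
(1) The substack $Z$ is locally defined by a bounded number of equations. Write $Z=[R/GL_N]$ with $R$ quasi-projective. Choose an affine-space bundle $R'\to R$ with $R'$ affine. Since $\Coh(\Sigma)$ has affine diagonal, the base change $f$ of $R'\to\Coh(\Sigma)$ to $\mathfrak Y$ is affine. So $Rf_!f^*\LL$ has depth $\ge n-O(1)$. This complex is filtered by finitely many shifts of $\LL_!$, and the lowest perverse cohomology of the first shift cannot cancel. The claim follows.

(2) Locally choose a presentation $a:\C^j\to\C^{j+r}$ at $x$. Argue as in (1), using the space of maps $a':\C^r\to\C^{j+r}$ with $\det(a,a')\ne0$. Its non-empty fibres are $GL_r\times\C^{rj}$.
\end{proof}

Consequently, for $k\gg0$, a local system on one of these loci extends uniquely from one truncation to any other.

\section{A Lefschetz theorem for parabolic sheaves}

Fix a type $\tau$, and write $\T=\T^b_\tau(v_k)$.

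\begin{defn}
A locally closed condition on $E$ is \emph{negligible} if, for all $v$, $b$ and $q$, there is a $k_0$ such that
\[
H^i(\T,\LL_!)=0\qquad(i\le q,\ k\ge k_0)
\]
for every local system $\LL$ on the locus where the condition holds.
\end{defn}

A condition that has a finite stratification by negligible conditions is negligible.

\begin{thm}\label{lef}
\begin{enumerate}
\item For every test curve $C$ and every bounded $Z\subset\Coh(C)$, the condition $E|_C\in Z$ is negligible.
\item For every $x\notin D\cup S$ and every $j$, the condition $\tau_x(E)\le j$ is negligible.
\end{enumerate}
\end{thm}

The proof is given after Lemmas \ref{FL} and \ref{thin}.

\subsection{\it Removing a boundedness condition}

\begin{lem}\label{FL}
Let $C$ be a test curve, and let $\mathcal U$ be one of the following conditions.
\begin{enumerate}
\item[(a)] $E$ is locally free at a given point $x\in C\setminus D$.
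\item[(b)] $E|_{C'}\in Z$. Here $C'$ is a test curve meeting $C$ transversally off $D$, and $Z$ is bounded and consists of sheaves locally free at $C\cap C'$.
\end{enumerate}
Suppose that ``\,$\mathcal U$ and $E|_C\in\Omega$'' is negligible for every bounded open $\Omega\subset\Coh(C)$. Then $\mathcal U$ is negligible.
\end{lem}

\begin{proof}
Put $\Delta=x$ in case (a) and $\Delta=C\cap C'$ in case (b). Given $q$, choose a line bundle $L$ on $C$ of very negative degree. Let $\N$ be the stack of pairs $(E,[\phi])$ with $0\ne\phi:E\to L$, and let $p:\N\to\T_\tau(v_k)$ be the projection. It is projective, with fibres $\PP^{h-1}$, where $h=\hom(E,L)$.

\emph{Step 1.} The powers of the hyperplane class give a map $\bigoplus_{i\ge0}\Lambda[-2i]\to Rp_*\Lambda$. The cohomology of its cone in degree $2i-1$ is the constant sheaf on $\{h\le i\}$, extended by zero, and its even cohomology vanishes. The condition $h\le i$ is a bounded open condition on $E|_C$. So, by hypothesis, $H^i(\T,\LL_!)$ injects into $H^i(p^{-1}\T,p^*\LL_!)$ for $i\le q$ and $k\gg0$.

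\emph{Step 2.} Let $\N'\subset\N$ be the open substack on which $E'=\ker\phi$ satisfies $\mu_{\max}(E'_0)\le\mu(E'_0)+b'$. For suitable $b'$ and $b''$ we have $p^{-1}\T^b_\tau\subset\N'\subset p^{-1}\T^{b''}_\tau$. We claim that $p^{-1}\T$ may be replaced by $\N'$.

The complex $R\Hom_C(E|_C,L)$ has two terms, so $\N$ is cut out to dimension $2rk-O(1)$. The sheaf $E|_C$ has a locally free quotient of degree at most $-h+O(1)$. By Lemma \ref{dim}(1), a set of dimension $2rk-e$ therefore has inverse image of dimension at most
\[
\max_h\big(2rk-\max(e,2h)+h\big)+O(1)\le 2rk-e/2+O(1).
\]
In particular $\N'\setminus p^{-1}\T$ is small. In case (b) the claim follows from Lemma \ref{depth}(1) and (D3). In case (a), stratify the difference by $j=\tau_x$. The loss of depth is $rj$, while the codimension is at least $j^2/2-O(1)$. So the claim follows again.

\emph{Step 3.} Stratify $\N'$ by the class $\beta$ of the line bundle $I=\operatorname{im}\phi$. Let $\mathfrak P_\beta$ parametrise surjections $E\to Q$ onto sheaves of class $\beta$ on $C$, together with a nonzero map $Q\to L$ up to scalars. It is proper over $\N$. The inverse image of the stratum is the open set where $Q$ is torsion-free, and this set maps bijectively onto the stratum.

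The map sending a point of $\mathfrak P_\beta$ to $E'=\ker(E\to Q)$ is also proper, because $E$ is recovered from the subsheaf $Q(-C)\subset E'|_C$. Moreover $E'$ has finite colength in $\ker\phi$, so the condition defining $\N'$ depends only on $E'$. By proper base change, it suffices to fix $E'$ and $I\subset L$, and to show that $H^i_c$ vanishes for $i\le q$ on the space of classes
\[
[e],\qquad e\in W=\Ext^1(I,E')=\Hom(I(-C),E'|_C),
\]
for which $E$ satisfies $\mathcal U$.

On this space, $E'$ is locally free at $\Delta$ and $e$ is nonzero at each point of $\Delta$. Let $W_0\subset W$ consist of the maps vanishing on $\Delta$. Adding an element of $W_0$ to $e$ preserves $\mathcal U$: in case (b), $E|_{C'}$ is the extension of $I|_\Delta$ by $E'|_{C'}$ with class $e|_\Delta$. So our space is an affine bundle with fibre $W_0$ over a subset of $\PP(W/W_0)$. Its compactly supported cohomology with any local coefficients vanishes below $2\dim W_0$. By Riemann--Roch, $\dim W_0\ge-r\deg L-O(1)$, with a constant independent of $L$ and $I$. This exceeds $q$ if $L$ is negative enough.
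\end{proof}

\subsection{\it The Donaldson--Uhlenbeck morphism}
Call a sheaf $F$ on $C$, with torsion $T$, \emph{thin} if $\Hom(F/T,T)=0$. Bundles are thin. The other thin sheaves account for the singularities trapped on $D$.

\begin{lem}\label{thin}
Every thin sheaf $F$ of rank $r$ has an open neighbourhood $U\subset\Coh(C)$ such that $E|_C\in Z$ is negligible for all bounded $Z\subset U$.
\end{lem}

\begin{proof}
\emph{Step 1: an auxiliary flag.} The torsion of $F$ is supported at the orbifold points, and at each of them it misses some character. So there is a line bundle $W$ on $C$ with $\pi_*(F\otimes W)$ locally free and $H^1(F\otimes W)=0$. Put $h=h^0(F\otimes W)$.

Choose a test curve $C'$ of large degree, meeting $C$ transversally off $D$. We can then choose, one after another, distinct points $y_1,\dots,y_h\in C\cap C'$ and linear forms on the fibres $F_{y_i}$ such that
\begin{equation}\label{forms}
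H^0(F\otimes W)\longrightarrow\C^h\quad\text{is bijective.}
\end{equation}
Let $U$ consist of the sheaves that are locally free at $C\cap C'$, have $H^1(F\otimes W)=0$, and admit such forms at the $y_i$.

Put $\Sigma=C+C'$. By Lemma \ref{FL}, with the two curves interchanged, it suffices to treat a bounded $Z\subset\Coh(\Sigma)$ lying over $U$. After stratifying $Z$, we may assume that the restrictions to $C'$, modulo torsion, have constant local types. Since $r\ge2$, they all surject onto one line bundle $L'$ of large degree, with any prescribed nonzero forms at the $y_i$.

Let $\X^+$ be obtained from $\X$ by extracting a square root of $C'$. A torsion-free sheaf $E^+$ on $\X^+$ is a torsion-free sheaf $E$ on $\X$ with a quotient $Q$ of $E|_{C'}$. We take $Q$ in the class of $L'$. The class of $E^+$ is then admissible, with multiplicities $r-1$ and $1$ along $C'$.

Let $Z^+$ be the bounded substack of the relative Quot stack over $Z$ on which $Q$ is a line bundle and the forms $E_{y_i}\to Q_{y_i}$ satisfy \eqref{forms}. The map $f:Z^+\to Z$ is surjective. Twisting $W$ by the ideal of the new orbifold points $y_i$ gives a line bundle $W^+$, and
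\begin{equation}\label{theta}
H^*(C,E^+\otimes W^+)=0\quad\text{on }Z^+ .
\end{equation}

\emph{Step 2: it suffices to show that $Z^+$ is negligible on $\X^+$.} Stratify $Z$ so that $f$ is topologically locally trivial. Let $\mathbb V=R^af_!\Lambda$ be the lowest nonzero direct image. The map $E^+\mapsto E$ is proper. So, if $Z^+$ is negligible, then $(\LL\otimes\mathbb V^\vee\otimes Rf_!\Lambda)_!$ has no cohomology in degrees $\le q+a$. Suppose that the vanishing is known below degree $q$ for all local systems over $Z$. Then
\[
H^q(\LL_!)\hookrightarrow H^q\big((\LL\otimes\mathbb V^\vee\otimes\mathbb V)_!\big)\hookrightarrow H^{q+a}\big((\LL\otimes\mathbb V^\vee\otimes Rf_!\Lambda)_!\big)=0 .
\]
From now on we drop the signs $+$. Thus $C'$ is a component of $D$, and one multiplicity equals $1$.

\emph{Step 3: new weights.} Write $W=\pi^*W_0(\sum t_p\tilde p)$. Here $\tilde p$ is the orbifold point over $p\in C\cap D_a$, and $0\le t_p<n_a$. Let $N$ be a common multiple of the numbers $C\cdot D_a$. Let $\varphi_a:\Z\to\Z$ be the non-decreasing function with $\varphi_a(i+N)=\varphi_a(i)+n_a$ whose values on $[0,N)$ are the $t_p$, for $p\in C\cap D_a$, each repeated $N/(C\cdot D_a)$ times.

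The system $(E_{\varphi(i)})_{i\in\Z^c}$ is a torsion-free sheaf on the root stack of order $N$. Let $E_Y$ be its pull-back to a Kawamata cover $Y\to X$ with group $\Gamma$ \cite{KMM}. The functor $E\mapsto E_Y$ is exact and preserves flat families. The slope of $E_Y$ defines rational weights for $E$, some of which may coincide. If $E$ is semistable for these weights, then $E_Y$ is $\mu$-semistable. If $E$ is stable, then $E_Y^{**}$ is polystable.

Choose distinct generic rational weights $\gamma$ close to these. Every $\gamma$-semistable $E$ then has $E_Y$ semistable. Because one multiplicity is $1$, every $\gamma$-semistable sheaf is $\gamma$-stable. So the moduli space $M$ of $\gamma$-stable sheaves of class $v_k$ is projective. Indeed, it is a union of components of a moduli space of equivariant sheaves on a Kawamata cover for $\gamma$, and Simpson's construction \cite{Si} applies to these as modules over a finite $\OO_X$-algebra.

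The determinant of $R\Gamma(C,E\otimes W)$ gives a section of a line bundle $\mathcal L$ on $M$. Let $\Theta$ be its zero set. By \eqref{theta}, $\Theta$ is disjoint from the locus defined by $Z$.

Let $M'$ be a fibre of $\det:M\to\Pic(X)$. Sending $E$ to $E_Y$ defines a morphism $g$ from $M'$ to the Donaldson--Uhlenbeck space of $Y$ \cite{Li1}, \cite[\S8.2]{HL}. That space is projective and is polarised by a multiple of the determinant line bundle of an ample curve. Its points determine the double dual of the associated graded sheaf. We need two properties of $g$.

First, $\mathcal L$ is numerically a positive multiple of the pull-back of this polarisation. We have
\[
\mathcal L^{-1}=\det R\Gamma(C,E_0\otimes W_0)\otimes\bigotimes_{a}\bigotimes_{p\in C\cap D_a}\det\big((E_{t_p\mathbf e_a}/E_0)|_p\big),
\]
where $\mathbf e_a$ is the $a$-th basis vector and restriction to $p\in D_a$ is derived. The direct image of $\OO_Y$ on the root stack of order $N$ is a multiple of the regular representation at each point. So the determinant of the cohomology of $E_Y$ on the inverse image of $C$ is $|\Gamma|$ times the same expression, with the factor at each $p$ replaced by its average over the values $\varphi_a(i)$, $0\le i<N$. Numerically, each factor is unchanged when $p$ moves along $D_a$. The two classes are therefore proportional modulo the class of $\det E_x$. Both are normalised to have weight zero under scalars, so they are proportional.

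Secondly, the fibres of $g$ are small, uniformly. Discard the small set of Lemma \ref{dim}(3). On a fibre, the polystable bundle $E_Y^{**}$ is then fixed. It has finitely many $\Gamma$-structures up to isomorphism, so there are finitely many possibilities for $E_{\varphi(0)}^{**}$. The subsheaves of colength $\ell$ of a fixed bundle on $X$ depend on $(r+1)\ell$ parameters \cite{EL}, and $\ell\le k+O(1)$ by the Bogomolov inequality. As $r+1<2r$, Lemma \ref{dim}(2) applies. Let $d_k$ be the largest dimension of a fibre, so that $2rk-d_k\to\infty$.

\emph{Step 4: vanishing.} By Lemma \ref{depth} and (D3), we may use the $\gamma$-stable truncation. Since it is a $\mathbb G_m$-gerbe, we may work on $M$ itself. Let $i:M_\tau\to M$ be the inclusion, and put $\mathcal F=Ri_*\LL_!$. It has depth $\ge2rk-O(1)$. We must show that $H^j(M,\mathcal F)=0$ for $j\le q$.

Near an unobstructed point, the stack is smooth over a product. One factor is the deformation space of $(E|_\Sigma,\det E)$. The other is the space of presentation matrices at $S$. The sheaf $\LL_!$ is constructible for a product stratification, so $Ri_*$ commutes there with extension by zero in the first factor. Hence $\mathcal F|_\Theta$ is supported on a small set. By (D2) and (D3), it has no cohomology in low degrees. It remains to treat $H^j_c(M\setminus\Theta,\mathcal F)$. By the Leray spectral sequence and (D2), we may replace $M$ by $M'$.

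Let $V\subset M'$ be a general hypersurface section of large degree. It contains no positive-dimensional component of a fibre of $g$. Since $\mathcal L$ is nef, $M'\setminus(\Theta\cup V)$ is affine. By (D1), restriction to $V\setminus\Theta$ is injective on $H_c^j$ for $j$ below the depth. After $d_k$ such cuts, $g$ is finite, so $\mathcal L$ is ample and the complement of $\Theta$ is affine. Thus $H^j_c=0$ for $j<2rk-d_k-O(1)$, and this bound tends to infinity.
\end{proof}

\subsection{\it Completion of the proof of Theorem \ref{lef}}
(1) We use induction on $q$ and then on the length of the torsion, for all admissible $v$ at once. We may assume that the torsion $T$ of the members $F$ of $Z$ has a constant class.

Consider the stack of pairs $E\subset E''\subset E(C)$ with $E''/E$ of that class. It is proper over $E$ and over $E''$. Over the locus $E|_C\in Z$, the first projection is bijective, with $E''/E=T(C)$. Put $K=F/T$ and $F''=E''|_C$. Then
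\[
0\to K\to F''\to T(C)\to0,\qquad F\simeq K\oplus T .
\]
The second projection $p$, together with the locus $F\in Z$, is pulled back from a relative Quot stack over $\Coh(C)$. So the sheaves $R^ip_*\LL_!$ are constructible for a stratification of a bounded substack of $\Coh(C)$, and this stratification does not depend on $k$. By the induction on $q$, only $R^0p_*\LL_!$ matters.

The torsion $T''$ of $F''$ injects into $T(C)$. Strata on which it is shorter than $T$ are handled by the second induction. If it has the same length, the fibre is the affine space of splittings of $F''$, of dimension $\hom(F''/T'',T'')$. There $R^0p_*\LL_!$ vanishes unless $F''$ is thin. The thin strata are covered by Lemma \ref{thin}.

(2) For $j=0$, combine (1) with Lemma \ref{FL}(a). In general, stratify by the length $\ell$ of $(E^{**}/E)_x$. Consider the pairs $E\subset E''$ whose quotient has length $\ell$ and is supported at $x$. This stack is proper over $E$ and over $E''$. The inverse image of the stratum is the open set where $E''$ is locally free at $x$, and it maps bijectively onto the stratum.

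Push $\LL_!$ forward to $\T^b_\tau(v_{k-\ell})$. The cohomology sheaves are local systems on $\{\tau_x=0\}$, extended by zero. For $\ell\ge\ell_0(j,q)$ they vanish in degrees $\le q$, by Lemma \ref{orbit} of the Appendix. The remaining finitely many values of $\ell$ are covered by the case $j=0$. \qed

\subsection{\it The Hecke correspondence}
Fix $x\notin D\cup S$. Let $\mathfrak H_k$ be the stack of pairs $E\subset E''$ with $E\in\T^b_\tau(v_k)$ and $E''/E\simeq\C_x$. The quotient $E''/E$ defines a line bundle on $\mathfrak H_k$.

\begin{cor}\label{hecke}
For $k\ge k_0(q)$, both maps
\[
\T^b_\tau(v_{k-1})\times B\mathbb G_m\longleftarrow\mathfrak H_k\longrightarrow\T^b_\tau(v_k)\times B\mathbb G_m
\]
induce isomorphisms on homology in degrees $\le q$, with coefficients in any local system of abelian groups on the target.
\end{cor}

\begin{proof}
The fibres over $E''$ and over $E$ are projective spaces, of dimensions $r-1+\tau_x(E'')$ and $\tau_x(E)-1$. The line bundle has degree $\pm1$ on them. As in Step 1 of Lemma \ref{FL}, the cones of the comparison maps have cohomology sheaves that are constant on the sets $\{\tau_x\le j\}$ and extended by zero. Apply Theorem \ref{lef}(2) to the dual of the regular representation of $\pi_1$, over every prime field.
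\end{proof}

\begin{rem}\label{uniform}
The bound $k_0$ depends on $S$ only through numerical data, and through the requirement that $S$ avoid $x$ and finitely many test curves. This is a Zariski open requirement, so finitely many choices cover all $S$ of a given size. Hence one $k_0$ serves for all types with $|S|$ and $\dim\tau_y$ bounded.
\end{rem}

\section{Realising topological families}

\begin{prop}\label{limit}
Let $C$ be a test curve and $x\in C\setminus D$.
\begin{enumerate}
\item For every $q$ there is a $b$ such that, for all large $k$, some family $P\to\T^b_\tau(v_k)$ induces a $q$-connected map $P\to\K_\tau(v_k)$.
\item Let $E$ be a family in $\T_{\tau,C}(v)$ over a polyhedron $P$, and suppose that it is null-homotopic in $\K_{\tau,C}(v)$. Then there is a $b$, and there are subschemes $\zeta$ supported at $x$ of arbitrarily large length $\ell$, such that $E\otimes I_\zeta$ is null-homotopic in $\T^b_\tau(v_{r\ell})$.
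\end{enumerate}
\end{prop}

\begin{proof}
Every bundle on $\X$ is a quotient of a sum of line bundles. Since all $r_{a,i}>0$, every line bundle is a summand of a split bundle with the rank and multiplicities of $v$. So in Proposition \ref{sst} we may always take $B=B_1\oplus\dots\oplus B_h$, where each $B_i$ has the rank and multiplicities of $v$. The restrictions of $B_i$ and of $v$ to a test curve then differ only by a multiple of $\delta$.

(1) Choose a $q$-connected map $P\to\K_\tau(v)$. By Proposition \ref{sst}, it is represented by a pair $(V,a)$ with $V$ a family of algebraic bundles. By Lemma \ref{gp} there is a map $B(-nC)\to V$ that agrees with $a$ at $S$ and has torsion-free cokernel $E$. The class of $E(-hnC)$ lies in $v+\Z\delta$.

Next choose an injection $G\to E|_C$, where $G$ is a fixed bundle on $C$ with the local types of $v$ and of very negative degree. Let $E'\subset E$ be the inverse image of $G$. Then $E'(-hnC)$ has class $v_k$, and every large $k$ occurs as $\deg G$ varies. The bound $b$ does not depend on $G$. The resulting map to $\K_\tau(v_k)$ differs from the original one by twists and by adding constant classes supported on $C$. It is therefore $q$-connected.

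(2) \emph{Step 1.} Choose a resolution $0\to B\to V\to E\to0$ over $P$. After enlarging $B$, Proposition \ref{sst} extends $V$ to a family of algebraic bundles over the cone on $P$. The map $a:B\to V$ extends continuously, with type $\tau$ at $S$ and injective near $x$. Attach a collar on which the extension class is scaled to zero. We obtain a family $V$ of torsion-free sheaves over a cone, equal to $E\oplus B$ on its base $P$.

Choose distinct test curves $C_i=\{s_i=0\}$ in $|C|$, for $1\le i\le h$, close to $C$ and meeting each other off $D$. Choose $x_i\in C_i$ close to $x$ and on no other $C_j$. The family $E$ is locally free along each $C_i$, and its restriction to $C_i$ is topologically constant. For $n\gg0$ put
\[
B'=\bigoplus B_i(-nC_i),\qquad u=\bigoplus s_i^n:B'\to B .
\]
Over $P$, choose $\psi=(\psi_i):B'\to E$ vanishing at $S$, with $\psi_i(x_i)$ invertible and $\psi_j(x_i)=0$ for $j\ne i$.

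Put $\Sigma=\sum C_i$, $L_i=B_i|_{nC_i}$ and $F_i=E(nC_i)/E$. The map $\psi_i$ induces an injection $L_i\to F_i$. The cokernel $E''$ of $(\psi,u):B'\to E\oplus B$ is the inverse image of $\bigoplus L_i$ in $E(n\Sigma)$. In particular it is torsion-free.

Trivialise $E_{x_i}$ by $\psi_i$. Then $(\psi,u)(x_i)$ is a constant injection, so it is homotopic to $a(x_i)$ through injections. It therefore extends over the cone as an injection. At $S$ we prescribe the values $a\circ u$. By Lemma \ref{gp}, $(\psi,u)$ extends over the cone with these values and with torsion-free cokernel. Thus $E''$ is null-homotopic in some $\T_\tau^b$, through sheaves locally free at the $x_i$.

\emph{Step 2.} Let $z_i$ be the Cartier divisor on $nC_i$ defined by a local coordinate of $C_i$ at $x_i$. Tensor the null-homotopy with the ideal of the subscheme $\bigcup e z_i$ of $X$, for an integer $e\gg0$. This does not change $b$. It shows that the inverse image of $\bigoplus L_i(-ez_i)$ in $E(n\Sigma)$ is null-homotopic.

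The stack of bundles on the orbifold curve $C_i$ has the homotopy type of the classifying space of topological bundles, as in \cite{AB}. Restriction from $nC_i$ to $C_i$ is a homotopy equivalence. Hence, for some integer $d_i$, there is a homotopy $L_{i,s}$ of families of bundles on $nC_i$, from the constant family $L_i$ to $F_i(-d_iz_i)$.

For $e\gg0$, Lemma \ref{gp} gives injections $L_{i,s}(-ez_i)\to F_i$ that join the given injection to the inclusion $F_i(-(d_i+e)z_i)\subset F_i$. Their inverse images in $E(n\Sigma)$ give a homotopy in $\T^b_\tau$. It ends at $E(n\Sigma)\otimes I_\zeta$, where $\zeta$ is a fixed finite subscheme supported at the $x_i$ and at the crossings of the $C_i$. The length of $\zeta$ tends to infinity with $e$.

Finally, untwist by $n\Sigma$ and move $\zeta$ to $x$. This can be done inside the complement of $D$ in a neighbourhood of $C$ on which $E$ is locally free.
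\end{proof}

\section{Proof of the main theorem}

In this section coefficients are local systems of abelian groups on $\K_\tau$, and relative homology refers to the map $\theta$. We prove the following statement by induction on $q$.
\begin{enumerate}
\item[$P(q)$:] Given $v$, $b$ and a bound on $|S|$ and on the $\dim\tau_y$, there is a $k_0$ such that
\[
H_i\big(\K_\tau(v_k),\T^b_\tau(v_k);\LL\big)=0\qquad\text{for all }i<q,\ k\ge k_0\text{ and all }\LL .
\]
\end{enumerate}

\subsection{\it From sheaves to bundles}

\begin{lem}\label{vass}
Assume $P(q)$. Let $A$ be a test curve, or let $A=X$, $S=\emptyset$ and $v=[\mathbb E]$. Then, for $k\gg0$ and $i\le q$,
\[
H_i(\K_{\tau,A},\T^b_{\tau,A};\LL)\simeq H_i(\K_\tau,\T^b_\tau;\LL).
\]
\end{lem}

\begin{proof}
Fix $m\gg q$. Choose a smooth variety $M$ with a smooth, highly connected map to the unobstructed part of $\T^b_\tau$, and carrying a resolution $(V,a)$. Embed $M$ as a closed submanifold of a manifold $N_0$ to which $(V,a)$ extends, in such a way that $N_0\to\K_\tau$ is highly connected. We take $B$ large and all data real analytic.

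Put $N=N_0\times\C^e$. Over $N$, add to $a$ the linear combinations of $e$ homomorphisms vanishing at $S$. Choose these so that their values at any $m+1$ points of $A$ span. Let $N^A\subset N$ be the open set where $a$ is injective along $A$. If we enlarge the set of homomorphisms until it is dense, the spaces $N^A$ approximate $\K_{\tau,A}$. So it suffices to compare $(N^A,M\cap N^A)$ with $(N,M)$.

Let $\mathcal F$ be the cone of the map $\omega_M\to\omega_N$ of dualising complexes, tensored with $\LL$. Then $H_c^{-i}(U,\mathcal F)=H_i(U,U\cap M;\LL)$ for every open $U\subset N$. Let $\Xi\subset N\times A$ be the locus where $a$ is not injective, with its proper projection $\sigma$ to $N$. Exterior multiplication by $1$ gives an exact sequence
\[
0\to\Z_{N^A}\to\Z_N\to\sigma_*\Z\to\textstyle\bigwedge^2\sigma_*\Z\to\cdots .
\]
By $(*)$, for $p\le m+1$ the set where the fibre of $\sigma$ has at least $p$ points has real codimension at least $2p$, both in $N$ and in $M$. So the part of the sequence beyond $p=q$ does not contribute in our range. It is enough to prove that
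\begin{equation}\label{term}
H_c^{-i}\big(N,\mathcal F\otimes\textstyle\bigwedge^p\sigma_*\Z\big)=0\qquad(1\le p\le q,\ i\le q+p).
\end{equation}

Let $\sigma_p:\Xi_p\to N$ be the space of unordered sets of $p$ distinct points in the fibres of $\sigma$. The alternating product gives a map $\bigwedge^p\sigma_*\Z\to R\sigma_{p!}(\mathrm{sign})$. It is an isomorphism where the fibre of $\sigma$ is finite. Its cone lies in degrees $\le4p$, on a set of codimension greater than $2m$, and can be ignored.

Project $\Xi_p$ to the space of subsets $S'\subset A$ with $p$ elements. This space is stratified by complex manifolds. Over a point of a stratum of dimension $d$, the fibre is stratified by the loci $N_{\tau'}$, where $\tau'$ is a type on $S\cup S'$ that extends $\tau$. By $(*)$, their complex codimension $c'$ is at least $d+p$. The submanifold $M$ is transversal to them, so
\[
H_c^{-i}(N_{\tau'},\mathcal F)=H_{i-2c'}(N_{\tau'},M_{\tau'};\LL).
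\]
Only boundedly many $\tau'$ matter. For these, $(N_{\tau'},M_{\tau'})$ approximates $(\K_{\tau'},\T^b_{\tau'})$, by construction and by (D3). By $P(q)$, the group therefore vanishes for $i<q+2c'$. The Leray spectral sequence now gives vanishing for $i<q+2p$, which implies \eqref{term}.
\end{proof}

\subsection{\it The induction}
Fix a test curve $C$ and a point $x\in C\setminus D$.

We first show that $\T^b_\tau(v_k)$ is non-empty and connected for large $k$. Its set of components is independent of large $k$ by Corollary \ref{hecke}, and of $b$ by (D3). It is non-empty by Proposition \ref{limit}(1). Every component has dimension at least $2rk-O(1)$, so it contains unobstructed sheaves. By $(*)$ it then contains sheaves locally free along $C$. Proposition \ref{limit}(2), with $P$ a pair of points, shows that there is only one component. In particular $P(1)$ holds.

Now assume $P(q)$ with $q\ge1$. Let $\Phi_k$ be the homotopy fibre of $\T^b_\tau(v_k)\to\K_\tau(v_k)$. The Serre spectral sequence over the universal cover of $\K_\tau$ gives
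\[
R_k:=H_q\big(\K_\tau(v_k),\T^b_\tau(v_k);\Z[\pi_1\K_\tau]\big)\simeq\widetilde H_{q-1}(\Phi_k).
\]
It suffices to show that $R_k=0$. By Corollary \ref{hecke}, the Hecke correspondence gives isomorphisms $R_k\simeq R_{k+1}\simeq\cdots$ for $k\ge k_0$.

By Lemma \ref{vass}, every $\rho\in R_k$ comes from the homotopy fibre of $\T^b_{\tau,C}\to\K_{\tau,C}$. So $\rho$ is carried by a polyhedron $P$ with a family $E$ in $\T^b_{\tau,C}(v_k)$ and a null-homotopy of $E$ in $\K_{\tau,C}$. Take $\zeta$ as in Proposition \ref{limit}(2), and put $k'=k+r\ell$.

The family $E$ can be trivialised on a thickening of $x$. A fixed composition series of $\OO_\zeta^{\oplus r}$ then joins $E$ to $E\otimes I_\zeta$ by a chain of Hecke modifications with trivial line bundles. Hence the image $\rho'\in R_{k'}$ of $\rho$ is carried by the family $E\otimes I_\zeta$. For $\ell\gg0$ we may enlarge $b$ without changing $R_{k'}$, and this family is then null-homotopic in $\T^b_\tau(v_{k'})$.

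Thus $\rho'$ comes from the fibre $\Omega\K_\tau$ of $\Phi_{k'}\to\T^b_\tau(v_{k'})$. By Proposition \ref{limit}(1) and connectedness, the map $\Omega\K_\tau\to\Phi_{k'}$ factors up to homotopy through a $q$-connected space. So $\rho'=0$, and therefore $\rho=0$. The bound $k_0$ is uniform in $\tau$ by Remark \ref{uniform}. This proves $P(q+1)$.

\subsection{\it Completion of the proof of Theorem \ref{main}}
Take $S=\emptyset$ and $v=[\mathbb E]$. By Lemma \ref{dim}(3) and (D3), we may replace $\T^b$ by the $\alpha$-stable locus.

(1) By $P(q+2)$ and Lemma \ref{vass}, the map from the stack of stable bundles to $\K_{\emptyset,X}(v_k)=B\mathcal G_k$ is an isomorphism on homology in degrees $\le q$. This holds for all local systems pulled back from $\K(v_k)$.

The two spaces are compatible principal $BU(1)$-fibrations over $M^\alpha_k$ and $\mathcal B_k$. The lowest nonzero relative homology group is the same for the total spaces and for the bases. This gives the first assertion.

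The determinant $M^\alpha_k\to\Pic(X)$ is a fibre bundle over a component of $\Pic(X)$, which is a torus. Taking coefficients in the group ring of $H^1(X;\Z)$ gives the assertion for fixed determinant.

(2) In view of $P(q)$, it remains to compare fundamental groups. The map $\mathfrak H_k\to\T^b(v_{k-1})$ is proper with projective spaces as fibres, so it is bijective on $\pi_1$. By Corollary \ref{hecke}, the map $\mathfrak H_k\to\T^b(v_k)$ is surjective on $\pi_1$. We obtain compatible surjections
\[
\pi_1\T^b(v_{k_0})\to\pi_1\T^b(v_{k_0+1})\to\cdots\to\pi_1\K .
\]
The first group is finitely generated and the last is finitely presented. So the kernel of the composite is normally generated by finitely many loops. By $(*)$ we may take these loops to be locally free along $C$. By Proposition \ref{limit}(2), each of them dies for large $k$.

Hence $\theta$ is eventually bijective on $\pi_1$, and so it is highly connected. The space $\K$ is an $H$-space with $\pi_i=K^{-i}(\X)$, so its rational cohomology is a free graded commutative algebra. Dividing by $BU(1)$ removes one generator of degree two. Proposition \ref{sst} now gives the formula.

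(3) Under these hypotheses, the count $(*)$ improves by one. So the sheaves that are not locally free have codimension at least two in the unobstructed locus, and removing them does not change $\pi_1$. Likewise $\pi_1B\mathcal G_k=\pi_1\K$. By (2), the map in (1) is then bijective on $\pi_1$. It is also a homology isomorphism in the given range for all local systems, and the Hurewicz theorem applies. \qed

\section{Singular instantons}

\subsection{\it The spaces of Kronheimer and Mrowka}
Let $D$ be smooth, the rank two and the determinant trivial. For a cone-like K\"ahler metric, the irreducible singular instantons of instanton number $k$ and monopole number $l$ correspond to stable parabolic bundles \cite[Theorem 8.21]{KM}, \cite{Biq}. Theorem \ref{main}(1) therefore gives the homological Atiyah--Jones conjecture for these moduli spaces, with $l$ fixed and $k\to\infty$.

\subsection{\it The action does not control the topology}
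Bubbling is governed by the action, which is the second parabolic Chern class \cite{KM,BDP}. One might expect the theorem to hold whenever the action is large. This is false.

Take $X=\PP^2$ with $D$ a line, and take rank two, $c_1=c_2=0$ and a small weight $\alpha$. The underlying bundle of a stable parabolic bundle is then trivial. The moduli space is the space of holomorphic maps $\PP^1\to\PP^1$ of degree $l\ge1$, modulo $PGL_2$ acting on the target. The action $2\alpha l-\alpha^2$ tends to infinity with $l$.

An orbit of $PGL_2$ is rationally equivalent to the space of continuous maps of degree $l$. By Segal's theorem \cite{Se}, the moduli space therefore has $b_2=0$ for large $l$. On the other hand, $B\mathcal G$ fibres over $BU(1)^2$ with rationally trivial fibre $\Omega^3_0U(2)$, so $b_2(\mathcal B)=1$.

\subsection{\it Concluding remarks}
The degree zero case of Theorem \ref{main}, together with Lemma \ref{dim}(4), shows that for large $k$ the moduli space is non-empty, irreducible, normal and of the expected dimension, for all ranks and weights.

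Two questions are not settled here. Our bound $k_0$ is not explicit. For bundles outside the hypotheses of Theorem \ref{main}(3), in particular in rank two, we have determined the homology groups but not the homotopy groups.

\section{Appendix}

Let $R=\C[[z,w]]$, with maximal ideal $\mathfrak m$. Let $Q_{\ell,j}$ be the variety of submodules $M\subset R^r$ of colength $\ell$ that have at most $r+j$ generators.

\begin{lem}\label{orbit}
If $\ell>j^2\binom{q+3}{2}^2$, then $H^i_c(Q_{\ell,j},\LL)=0$ for all $i\le q$ and all local systems $\LL$.
\end{lem}

\begin{proof}
The automorphisms of $R$ tangent to the identity act on $Q_{\ell,j}$ through a unipotent group. We show that every orbit has dimension greater than $q$. This suffices, because the orbits are affine spaces and $Q_{\ell,j}$ has an invariant stratification whose strata have geometric quotients.

Suppose that the orbit of $M$ has dimension at most $q$. Consider the vector fields in $\mathfrak m^2\operatorname{Der}R$ that preserve $M$. They form an $R$-submodule of colength at most $q$, so they include $\mathfrak m^{q+2}\operatorname{Der}R$. Put $M'=M+\partial_zM+\partial_wM$. This is an $R$-module, and $M'/M$ is killed by $\mathfrak m^{q+2}$. The socle of $R^r/M$ has dimension at most $j$. Hence $M'/M$ has length at most $j\binom{q+3}2$.

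Now pass to initial modules for a local monomial order. The complement of $\operatorname{in}M$ consists of $r$ Young diagrams with $\ell$ boxes in all. The module $\operatorname{in}M'$ contains the derivatives of $\operatorname{in}M$. So it contains a box from every row and from every column of these diagrams. Hence $M'/M$ has length at least $\sqrt\ell$, which contradicts the hypothesis.
\end{proof}

\end{document}
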